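\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathbf M}\newcommand{\UU}{\mathbb U}
\newcommand{\VV}{\mathbb V}\newcommand{\WW}{\mathbb W}
\newcommand{\EE}{\mathbb E}\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\NS}{NS}

\title[Termination of K\"ahler flips]{Termination of K\"ahler flips reduces to the projective case}
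\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that termination of flips for compact K\"ahler varieties is equivalent to termination of flips for projective varieties. For a non-projective variety of dimension $n$, only the projective statement in dimension $n-1$ is needed. The proof rests on a projectivity criterion: a compact K\"ahler manifold is non-projective if and only if, over each of its points, some modification carries an effective divisor that has non-positive degree on every curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Das, Hacon and P\u aun \cite{DHP} constructed minimal models of effective K\"ahler fourfold pairs. Most of the K\"ahler minimal model program has since been established in every dimension. Contractions and flips exist \cite{HX}, the program with scaling terminates, and pseudo-effective klt pairs have good minimal models \cite{HW,HL}. Termination of \emph{arbitrary} sequences of flips is still open. It is known for fourfolds with rational coefficients \cite{OAI} and for projective klt pairs with big boundary \cite{Has}.

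A proof of termination for projective varieties would not obviously settle the K\"ahler case, since there is no evident way to algebraize an infinite sequence of flips. We show that it would. We work with generalized pairs whose nef part is a positive combination of line bundles (\S\ref{s:pairs}), which includes all ordinary pairs. Let $\mathrm T_n$ be the statement that there is no infinite sequence of flips of \emph{projective} generalized klt pairs of dimension at most $n$.

\begin{theorem}\label{t:main}
Let $(X,B+\M)$ be a compact K\"ahler generalized pair of dimension $n$ which is klt, or $\Q$-factorial and dlt.
\begin{enumerate}
\item If $X$ is not projective and $\mathrm T_{n-1}$ holds, then every sequence of flips starting from $(X,B+\M)$ terminates.
\item If $\mathrm T_n$ holds, then the same is true for every $X$.
\end{enumerate}
\end{theorem}

Thus the K\"ahler and projective termination conjectures are equivalent, and a counterexample of least dimension would be projective. We do not prove $\mathrm T_n$ itself, and we do not treat transcendental nef parts. The theorem also holds with rational coefficients in both hypothesis and conclusion. With \cite{OAI}, it therefore applies unconditionally to non-projective fivefolds with rational coefficients. Likewise, termination for projective fivefolds gives termination for non-projective sixfolds.

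The geometric input is the following unconditional result. Curves are always compact.

\begin{theorem}\label{t:traps}
A compact K\"ahler manifold $X$ of positive dimension is non-projective if and only if for every $x\in X$ there are a modification $\pi:X'\to X$ and an effective divisor $G$ on $X'$ such that $x\in\pi(\Supp G)$ and $G\cdot C\le0$ for every curve $C\subset X'$.
\end{theorem}

A curve that meets $G$ is contained in $G$. So a compact K\"ahler manifold with one Zariski dense connected union of curves is projective. This strengthens Campana's criterion \cite{Cam1}, which requires a chain of curves through any two general points.

Here is how Theorem \ref{t:traps} leads to Theorem \ref{t:main}. We add $tG$ to the boundary and $-tG$ to the nef part. The adjoint class, and hence the sequence of flips, is unchanged. As $t$ grows, log canonical centers appear along $G$, and special termination shows that the flips eventually avoid $G$. Since $G$ can pass through any point, each discrepancy changes only finitely often. Lower semicontinuity of minimal log discrepancies then ends the sequence.

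To prove Theorem \ref{t:traps} we use abundance to locate the non-projectivity of $X$, either in a simple manifold or in a family of tori over a projective base. In each case we find a big class on a quotient of $X$ that vanishes on all curves, or a Hodge locus that contains all curves meeting it.

\begin{remark}
The use of thresholds and special termination follows Birkar \cite{Bir} and \cite{DHP}, where the auxiliary divisor is an effective multiple of $K_X+B$. The last step of the proof adapts Shokurov's argument \cite{Sho}. The closest earlier induction known to us is \cite{MRC}, for projective uniruled pairs whose maximal rationally connected fibration has positive-dimensional base. Proposition \ref{p:isotropic} is a special case of the SYZ conjecture, for which we claim no priority. Its proof adapts the diagonal and determinant method of OpenAI's proof of non-vanishing (see \cite{Jet}).
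\end{remark}

Part 1 contains preliminaries. Theorem \ref{t:traps} is proved in Part 2 and Theorem \ref{t:main} in Part 3.

\part{Preliminaries}
\section{Preliminaries}

Varieties are irreducible reduced complex spaces, and $a(X)$ is the algebraic dimension. A \emph{cover} is a generically finite surjective morphism of compact varieties.

\subsection{Pairs and flips}\label{s:pairs}
A \emph{generalized pair} $(X,B+\M)$ consists of a normal variety $X$, a projective log resolution $p:W\to X$, an $\R$-divisor $B_W$ with $B=p_*B_W\ge0$, and $\M=\sum\mu_jM_j$. Here $\mu_j\ge0$ and the $M_j$ are line bundles on $W$ of non-negative degree on every curve. We require that $K_W+B_W+\M$ be the pull-back of an $\R$-line bundle on $X$, called the \emph{adjoint class}. Replacing $W$ by a higher model does not change the pair. For projective $X$ these are the usual NQC generalized pairs \cite{BZ,HLi}. Log discrepancies $A(E)$, and the klt, dlt and lc conditions, are defined as usual. We say that $X$ is \emph{$\Q$-factorial} if every reflexive sheaf of rank one has an invertible reflexive power.

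A \emph{flip} is a diagram $X_i\to Z_i\leftarrow X_{i+1}$ of small projective bimeromorphic morphisms of normal compact K\"ahler varieties, not both isomorphisms. The boundary and nef part are carried along, and the adjoint class is anti-ample over $Z_i$ on $X_i$ and ample over $Z_i$ on $X_{i+1}$. (In $\mathrm T_n$ it is equivalent to allow only $\Q$-factorial extremal flips, by passing to small $\Q$-factorializations.) Let $P_i\subset Z_i$ be the set over which one of the two morphisms is not an isomorphism. Let $F_i\subset X_i$ and $F_i^+\subset X_{i+1}$ be its preimages. On a common resolution, the difference of the two crepant boundaries is effective by the negativity lemma, and its support is the full preimage of $P_i$. Hence
\begin{equation}\label{e:mono}
A_i(E)\le A_{i+1}(E),\quad\text{strictly if and only if }c_{X_i}(E)\subset F_i .
\end{equation}

We use two facts about projective morphisms of analytic varieties.
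\begin{enumerate}
\item[(M1)] Let $Y\to Z$ be projective and bimeromorphic, with $Z$ compact. For a $\Q$-factorial dlt generalized pair on $Y$ one can run the MMP over $Z$ with ample scaling. It terminates if all steps lie over a compact set $P$ and, over a neighborhood of $P$, the adjoint class is that of a generalized klt pair. See \cite{Fuj22} and \cite[Theorem 1.4]{DHP}. Locally over $Z$, the nef part plus a small ample class can be replaced by a boundary.
\item[(M2)] Generalized log canonical thresholds satisfy the ACC when the dimension and the coefficients are fixed \cite{BZ,HX2}.
\end{enumerate}

\subsection{Results on K\"ahler varieties}
\begin{enumerate}
\item[(K1)] A non-uniruled compact K\"ahler manifold has pseudo-effective canonical class \cite{Ou}. A compact K\"ahler klt pair with rational boundary and pseudo-effective adjoint class has a good minimal model \cite[Corollary 1.2]{HW}. This rests on OpenAI's abundance theorem.
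\item[(K2)] A compact K\"ahler klt variety with $K\sim_\Q0$ has a finite quasi-\'etale cover which is a product of a torus, projective Calabi--Yau varieties and irreducible symplectic varieties \cite{BGL}. On every quasi-\'etale cover of an irreducible symplectic variety $S$, the symplectic form generates the algebra of reflexive forms.
\item[(K3)] For such $S$, the Beauville--Bogomolov form $q$ has signature $(1,h^{1,1}-1)$ on $H^{1,1}(S,\R)$, and $\alpha^{\dim S}$ is a fixed positive multiple of $q(\alpha)^{\dim S/2}$. If $S$ is not projective, then $q$ is negative semidefinite on $\NS(S)$ \cite{BL}. The tangent sheaf is semistable for every K\"ahler class \cite{Gue}. A nef and big class that is positive on all curves is K\"ahler \cite{HX}.
\item[(K4)] A fibration of compact K\"ahler manifolds factors meromorphically through a fibration that induces the algebraic reduction on very general fibers \cite{Cam2}. A variety in Fujiki's class $\mathcal C$ is Moishezon if any two general points are joined by a chain of curves \cite{Cam1}.
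\item[(K5)] A compact K\"ahler manifold of positive dimension with $a=0$ has a cover that dominates a \emph{simple} manifold (Fujiki; see \cite[\S2]{COP}). Simple means that the dimension is at least two and no proper positive-dimensional subvariety contains a very general point.
\end{enumerate}

\subsection{Cycles and minimal log discrepancies}
For a compact analytic space $W$, let $c_d(W)$ be the dimension of the span of the $d$-dimensional subvarieties in $H_{2d}(W,\Q)$.

\begin{lemma}\label{l:cycles}
Let $W\supset F$ and $W'\supset F'$ be closed analytic subsets of compact K\"ahler varieties $X$ and $X'$. Suppose that a bimeromorphic map $X\dashrightarrow X'$ is an isomorphism near $W\setminus F$ and sends this set onto $W'\setminus F'$. If $\dim F'<d$, then $c_d(W')\le c_d(W)$. The inequality is strict if $F$ contains a $d$-dimensional subvariety.
\end{lemma}
\begin{proof}
By taking strict transforms, the two spans have the same image in the Borel--Moore homology of $W\setminus F$. Restriction is injective on $H_{2d}(W')$. On $H_{2d}(W)$ it kills the class of any subvariety of $F$, and that class is non-zero since $X$ is K\"ahler.
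\end{proof}

For a generalized klt pair and a proper subvariety $Q$, let $\mld(Q)$ be the least log discrepancy of a divisor with center $Q$. A log resolution shows that $x\mapsto\mld(x)$ is constructible and equals $\mld(Q)+\dim Q$ at general points of $Q$. Landi \cite{Lan} proved that this function is lower semicontinuous for algebraic pairs.

\begin{lemma}\label{l:lsc}
For a generalized klt pair on an analytic variety $X$ of dimension $n$, the function $x\mapsto \mld(x)$ is lower semicontinuous in the Zariski topology. In particular $\mld(x)\le n$.
\end{lemma}
\begin{proof}
By constructibility, it suffices to prove that $\mld(x)\le n$, and that $\mld(x)\le A(E)+\dim c_X(E)$ whenever $x\in c_X(E)$. We work near $x$.

Choose an effective divisor $D$ on $W$ with $-D$ ample over $X$. Replace $\M$ by $\epsilon D$ plus a general representative of $\M-\epsilon D$ with tiny coefficients. This multiplies all log discrepancies by $1+O(\epsilon)$. After a further perturbation we may assume that $\M=0$ and $B$ is rational.

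Choose a finite map $(X,x)\to(\C^n,0)$. Take a log resolution $W$ with snc divisor $\sum E_j$ that contains $E$ and $\Supp B_W$, and such that the fiber over $x$ is a union of some of the $E_j$. Then $W$ is defined by a projective scheme over $\C\{z_1,\dots,z_n\}$. By Popescu's theorem this ring is a filtered colimit of smooth $\C[z]$-algebras. As in \cite[Proposition 4.2]{HW}, any finite amount of data therefore descends to a smooth algebraic variety $T$. It has dimension $n+c$ for some $c$, and it contains $(\C^n,0)$ as a submanifold germ $\{t_1=\dots=t_c=0\}$. We descend the following:
\begin{itemize}
\item $W\subset\PP^k\times\C^n$, with $k$ equations on each member of a finite affine cover;
\item the Cartier divisors $E_j$;
\item for each $j$, with $e_j=\dim c_X(E_j)$, a set of $n-e_j$ functions on $\C^n$ that vanish on $E_j$ and cut out a germ of dimension $e_j$.
\end{itemize}
We obtain $\mathcal W\to T$ and divisors $\mathcal E_j$.

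Along the fiber over $0$, the scheme $\mathcal W$ has dimension at least $n+c$, and $W=\mathcal W\cap\{t=0\}$. So there $\mathcal W$ is smooth, $\sum\mathcal E_j+\sum\{t_l=0\}$ is snc, and $\mathcal W\to T$ is generically finite. The image of $\mathcal E_j$ has dimension at most $e_j+c$. In particular, exceptional divisors remain exceptional.

After passing to a later term of the colimit, a trivialization of a multiple of $K_{W/\C^n}+B_W$ descends as well. Hence $\mathcal W$ is a log resolution of an algebraic klt pair on its Stein factorization over $T$, with $A(\mathcal E_j)=A(E_j)$. At the point over $0$ this pair has minimal log discrepancy $\mld(x)+c$. Landi's theorem bounds this number by $n+c$ and by $A(E_j)+e_j+c$.
\end{proof}

\part{Curves on non-projective K\"ahler manifolds}
\section{Traps}

\begin{definition}
A \emph{trap} on a normal compact variety $X$ is an effective Cartier divisor $G$ on a projective modification $\pi:X'\to X$ such that $G\cdot C\le0$ for all curves $C\subset X'$. It \emph{passes through} the points of $\pi(\Supp G)$. We say that $X$ is \emph{covered by traps} if one passes through each point.
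\end{definition}

The fibers of $\pi$ are connected by curves, so $\Supp G$ is a union of fibers. A projective variety has no non-zero trap, as one sees by intersecting with a general complete intersection curve.

\begin{lemma}\label{l:funct}
If a cover of $X$ has a dominant meromorphic map to a variety covered by traps, then $X$ is covered by traps.
\end{lemma}
\begin{proof}
Traps pull back under dominant maps, once these are resolved. Now let $G$ be a trap on a cover $\tilde X\to X$. By flattening, there is a projective modification $X'\to X$ such that the main component of $\tilde X\times_XX'$ is finite and flat over $X'$. The norm of the pull-back of $G$ is a trap, and it passes through the image of $\Supp G$.
\end{proof}

We have two sources of traps.

\begin{lemma}\label{l:big}
Let $f:Y\to S$ be a surjective morphism of compact K\"ahler manifolds, with $\dim S>0$. Suppose that $\beta$ is a big $(1,1)$-class on $S$ and that $f^*\beta\cdot C=0$ for every curve $C\subset Y$. Then $Y$ is covered by traps.
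\end{lemma}
\begin{proof}
Let $e$ be the exceptional divisor of the blow-up of $s\in S$. The class $\beta-\epsilon e$ is big for small rational $\epsilon>0$. By Demailly's regularization \cite{Dem}, on a higher model $\beta=\theta+G$, where $\theta$ is nef and $G\ge\epsilon e$ is a $\Q$-divisor. A multiple of $G$ pulls back to a trap through $f^{-1}(s)$.
\end{proof}

We use the Hodge theory of Deligne and Zucker \cite{Zuc} for cohomology with coefficients in a variation of Hodge structure (VHS).

\begin{proposition}\label{p:hodge}
Let $Y$ be a compact K\"ahler manifold and $\WW$ an integral VHS of weight $-1$ on $Y$ with a real polarization. Suppose that a non-zero Hodge class in $H^1(Y,\WW_\Q)$ vanishes on the normalization of every curve. Then $Y$ is covered by traps.
\end{proposition}
\begin{proof}
Take the class to be integral. Its harmonic representative is a real form
\[\varphi\in A^{1,0}(\mathcal W^{-1,0})\oplus A^{0,1}(\mathcal W^{0,-1}).\]
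Define a flat bundle $\mathcal E=\mathcal W\oplus\C h$ by $\nabla h=\varphi$, and give $h$ type $(0,0)$. This is a variation of mixed Hodge structure. Its lattice $\EE$ is an extension of $\Z$ by $\WW$.

Call a connected compact analytic set $V\subset Y$ \emph{flat} if $h$ is a flat section along $V$. On the normalization of a curve, $\varphi$ is exact, and its $L^2$ norm is computed by a cup product. So it vanishes there, and every curve is flat. For flat $V$ put $I(V)=H^0(V,\EE)$. Then $I(V)_\R=H^0(V,\WW_\R)\oplus\R h$. By the theorem of the fixed part, this is a constant mixed Hodge substructure along $V$.

\emph{Step 1: a set containing all curves that meet it.} Fix $y\in Y$. Choose a flat $V\ni y$ for which $I=I(V)\subset\EE_y$ has least rank. Let $\tilde Y\to Y$ be the component of the \'etale space of $\Hom(I,\EE)$ that contains the inclusion at $y$. The elements of $I_\C$ are flat sections on $\tilde Y$. Let $\mathfrak a\subset\OO_{\tilde Y}$ be the ideal generated by the components of the holomorphic sections
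\[ v \bmod F^p\mathcal E,\qquad v\in F^pI,\quad p\in\Z .\]
Let $Z$ be the connected component of its zero set through the base point.

At a point of $Z$, the map $I\to\EE$ preserves $h$, the Hodge decomposition and the polarization. So each element of $I$ has constant Hodge norm along $Z$. Since $\EE$ is a lattice and $Y$ is compact, $Z$ is compact. Its image $Z_Y\subset Y$ is flat and contains $V$. Also $Z_Y\ne Y$, since $\varphi\neq0$.

Let $V'$ be $Z_Y$, or the union of $Z_Y$ with a curve that meets it. Then $V'$ is flat, so $I(V')=I$ by minimality. Hence $V'$ lifts to $\tilde Y$, and the lift lies in $Z$. By uniqueness of lifts, $Z\to Z_Y$ is bijective. Moreover $Z_Y$ contains every curve that meets it. We may therefore regard $\mathfrak a$, near $Z$, as an ideal on $Y$ with zero set $Z_Y$.

\emph{Step 2: negativity.} Let $G$ be the divisor of $\mathfrak a$ on a log resolution. A curve that meets $G$ is contained in it. Locally, let $g=\prod z_j^{k_j}$ be an equation of $G$. For $v\in F^pI$ write $v=v'+g\rho$, with $v'\in F^p\mathcal E$ and $\rho$ holomorphic. Since $\nabla v=0$, Griffiths transversality gives
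\[ \frac{dg}{g}\otimes\rho+\nabla\rho\equiv0 \pmod{F^{p-1}}. \]
Taking residues shows that $\rho \bmod F^{p-1}$ is divisible by $\prod z_j$. So, modulo $F^{p-1}$, the first term is holomorphic and pulls back to zero on each $\{z_j=0\}$. The same then holds for $\nabla\rho$.

Thus on the normalization of a curve $C\subset\Supp G$, the class of $\rho$ lies in $\mathrm{Gr}_F^{p-1}\mathcal E$ and is killed by the Higgs field. As $v$ varies, these classes have no common zero, because $g$ generates $\mathfrak a$. They embed $\OO(G)|_C$ in the kernel of the Higgs field on a direct sum of copies of $\mathrm{Gr}_F\mathcal E|_C$. That Higgs bundle is semistable of degree zero \cite{Sim}, so $G\cdot C\le0$.
\end{proof}

\section{Algebraic dimension zero}

\begin{lemma}\label{l:det}
Let $V$ be a vector bundle of rank $f+1$ on a compact K\"ahler manifold $Z$. Let $\zeta$ be the class of $\OO(1)$ on its bundle of lines $P(V)$, and let $\gamma\in H^{1,1}(Z,\R)$. Suppose that on a smooth projective modification $\tilde P$ of $P(V)$ we have
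\[\gamma+s\zeta=\theta+N,\]
with $s\in\Q_{>0}$, $\theta$ K\"ahler and $N$ an effective $\Q$-divisor. Let $\pi:\tilde P\to Z$ be the projection, and $w$ the degree of $\theta^f$ on a fiber. For divisible $k\to\infty$, the sheaves
\[\cF_k=\pi_*\OO(k(s\zeta-N))\subset\mathrm{Sym}^{ks}V^*\]
have rank $r_k\sim wk^f/f!$, and
\[ \gamma+\frac{c_1(\cF_k)}{kr_k}\longrightarrow\frac{\pi_*\theta^{f+1}}{(f+1)w}. \]
The limit is pseudo-effective.
\end{lemma}
\begin{proof}
The class $s\zeta-N=\theta-\pi^*\gamma$ is $\pi$-ample. Apply Serre vanishing and Grothendieck--Riemann--Roch. The push-forward of a power of a K\"ahler form is a positive current.
\end{proof}

A positive current in $\gamma+s\zeta$ with analytic singularities (and rational exponent) gives such a decomposition with $\theta$ nef. We can make $\theta$ K\"ahler by changing $\gamma$ and $s$, and increasing $N$, by arbitrarily small amounts. We do so below without comment.

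\begin{proposition}\label{p:isotropic}
Let $S$ be a simple irreducible symplectic variety that contains no divisor. Then $S$ has no nef line bundle $L$ with $c_1(L)\ne0$ in $H^2(S,\R)$ and $q(L)=0$.
\end{proposition}
\begin{proof}
Suppose that $L$ exists. Let $n=\dim S$, let $X\to S$ be a resolution, and let $\omega$ be a K\"ahler class on $S$. Pull-backs are omitted from the notation. For a large integer $m$ put $\alpha=mL+\omega/m$. Below, $c$ and $C$ denote positive constants independent of $m$.

By (K3), $c\le\alpha^n\le C$. The Seshadri constant of a nef class $\gamma$ at a point $x$ is $\inf_{V\ni x}(\gamma^{\dim V}\cdot V/\mathrm{mult}_xV)^{1/\dim V}$ \cite{DP,Tos}. Since $X$ is simple, there is a constant $\epsilon>0$ such that $\alpha-\epsilon e$ is nef, where $e$ is the exceptional divisor over a very general point $y\in X$.

Let $p:Z=\PP(L_1\oplus L_2)\to X\times X$, where subscripts indicate the factors. Its dimension is $d=2n+1$. Let $\xi$ be the nef tautological class, and put $M=\alpha_1+\alpha_2+m\xi$. Then
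\begin{equation}\label{e:push}
p_*M^{k+1}=(k+1)\int_0^m\big(\alpha_1+tL_1+\alpha_2+(m-t)L_2\big)^k\,dt .
\end{equation}
As $\alpha-mL$ is nef, $cm\le M^d\le Cm$.

By semistability, a line bundle with a non-zero map to a tensor power of $\Omega_X^1$ has non-positive degree against $(\alpha+tL)^{n-1}$ for all $t\ge0$. Now let $\cN$ be a line bundle with a non-zero map to a tensor power of $\Omega^1_Z$. The relative anticanonical divisor of $p$ is the sum of the two sections $\xi-L_1$ and $\xi-L_2$. Filter the tensor power and decompose $\mathrm{Sym}^j(L_1\oplus L_2)$. This shows that $\cN$ is $p^*\cN_0$ minus a non-negative combination of these sections, where $\cN_0$ maps non-trivially to a tensor power of $\Omega^1_{X\times X}$. With $Z_y=p^{-1}(X\times\{y\})$, formula \eqref{e:push} gives
\begin{equation}\label{e:slope}
\cN\cdot M^{d-1}\le0,\qquad \cN|_{Z_y}\cdot\alpha^{n-1}\cdot\xi\le0 .
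\end{equation}

\emph{Step 1: subvarieties through a very general point $z\in Z$.}
Since $X$ is simple, the image of such a subvariety in $X\times X$ is a point, a slice, the whole product, or a generically finite correspondence that moves in a covering family.

In the last case, differentiating the family gives a non-zero meromorphic vector field on a finite cover of $S$. The symplectic form turns it into a meromorphic $1$-form. As $S$ has no divisors, the cover is quasi-\'etale and the form is reflexive. This contradicts (K2).

Over a slice or the whole product, a horizontal divisor other than the two sections gives a meromorphic section of a non-zero power of $L$. Since $S$ has no divisors, $L$ would be torsion. So the positive-dimensional subvarieties through $z$ are the fiber of $p$, the preimages of the two slices, and $Z$. They are smooth and have $M$-degree at least $cm$.

Hence the Seshadri constant $\epsilon_z$ of $M$ at $z$ is at least $cm^{1/d}$. If $M-te_z$ is pseudo-effective, intersecting with $(M-\epsilon_ze_z)^{d-1}$ gives $t\le T:=Cm^{1/d}$.

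\emph{Step 2: a subsheaf of large rank.}
Let $E=P(T_Z)$ be the exceptional divisor of the blow-up of the diagonal in $Z\times Z$. Put $\gamma_s=M_1+M_2-sE$. We have $\vol(\gamma_0)\ge cm^2$, and $\gamma_s$ is not big for $s>T$ by Step 1.

For small $s>0$, the divisor $E$ is not in the non-K\"ahler locus of $\gamma_s$. By convexity the same holds whenever $s>0$ and $\gamma_s$ is big. In that range the derivative of $\vol(\gamma_s)$ is $-2d$ times the restricted volume on $E$ \cite{WN,Tos26}. So for some rational $s\le T$ there is a K\"ahler current $R\in\gamma_s$ with analytic singularities whose restriction to $E$ has non-pluripolar mass at least $cm^2/T$. We may assume that the singularities of $R+s[E]$ come from an ideal on $Z\times Z$.

Let $\Lambda\cong X\times\PP^1$ be the preimage in $Z$ of the diagonal of $X\times X$. Let $\mu:Z'\to Z$ be its blow-up, with exceptional divisor $D$. Apply Lemma \ref{l:det} to $\mu^*T_Z$, the class $\gamma=2M$ and the pull-back of $R|_E$. We obtain $\theta,w,\cF_k$, with $\theta^{2d-1}\ge cm^2/T$. Write
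\[\det\cF_k=\mu^*\cN_k-j_kD.\]
Then $\cN_k$ satisfies \eqref{e:slope}. The integer $j_k$ is at least the order of vanishing along $D$ of the maximal minors of $\cF_k\to\mu^*\mathrm{Sym}^{ks}\Omega^1_Z$.

The numbers $a_i=\theta^{d-1+i}\cdot M^{d-i}$ form a log-concave sequence. We have $a_0=wM^d$, and $a_1\le2d\,wM^d$ by Lemma \ref{l:det} and \eqref{e:slope}. Thus $\theta^{2d-1}\le Cwm$, and so $w\ge cT^{d-1}$. Since $w\le s^{d-1}$ and $s\le T$, we conclude that
\begin{equation}\label{e:rank}
s\ge cm^{1/d},\qquad r_k\ge c(ks)^{d-1}.
\end{equation}

\emph{Step 3: a second diagonal.}
Let $\Sigma=\Lambda\times_{\PP^1}\Lambda\cong X\times X\times\PP^1$, a submanifold of $Z\times Z$. Let $u$ be the generic Lelong number of $R$ along $\Sigma$. We claim that $s-u\le C$.

Restrict the normal bundle of $\Sigma$ to a very general slice $X\times\{y\}\times\{t\}$, and call the result $V$. It has a filtration whose quotients are $T_X$ and trivial bundles. Take the leading terms along $\Sigma$ of the ideal defining $R$. They give a positive current on $P(V)$ in the class $2\alpha+mL+u\zeta$. Their coefficients vanish at $y$ to normalized order at least $s-u$, because the Lelong number along the diagonal of $Z\times Z$ is $s$.

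Apply Lemma \ref{l:det} on the blow-up of $y$, with $\gamma=2\alpha+mL-(s-u)e$, and intersect with $(\alpha-\epsilon e)^{n-1}$. The determinants contribute non-positively, by semistability. Hence $(s-u)\epsilon^{n-1}\le3\alpha^n$, which proves the claim.

\emph{Step 4: the contradiction.}
The strict transform of $\Sigma$ meets $E$ in $P(T_{\Lambda/\PP^1})$. So $R|_E$ has Lelong number at least $s-C$ along this subvariety. Choose local coordinates $(x,x',t)$ on $Z$, with $\Lambda=\{x'=0\}$ and $t|_\Lambda$ a coordinate on $\PP^1$. Consider a local section of $\cF_k$ and a monomial of degree $i$ in the $dx$. The coefficient of this monomial vanishes along $D$ to order at least $i-Ck$.

At most $C\delta(ks)^{d-1}$ monomials have $i<\delta ks$. By \eqref{e:rank}, this is at most $r_k/2$ for a small constant $\delta$. Each maximal minor involves $r_k$ distinct monomials, so
\[ j_k\ge\tfrac12kr_k(\delta s-C). \]
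On the other hand, $2M+(\cN_k-j_kD)/(kr_k)$ converges to a pseudo-effective class. Restrict it to the strict transform of a very general $Z_y$, and intersect with $(\alpha-\epsilon e)^{n-1}\xi$. By \eqref{e:slope} we get $\limsup j_k/(kr_k)\le C$. So $s\le C$, which contradicts \eqref{e:rank} for large $m$.
\end{proof}

\begin{proposition}\label{p:a0}
A compact K\"ahler manifold $X$ of positive dimension with $a(X)=0$ is covered by traps.
\end{proposition}
\begin{proof}
By (K5) and Lemma \ref{l:funct} we may assume that $X$ is simple, and hence not uniruled. It has finitely many prime divisors. Let $D$ be their sum. By (K1), $K_X$ is $\Q$-effective and $(X,\epsilon D)$ has a good minimal model. Its adjoint class is torsion since $a(X)=0$. So $D$ is contracted, and the model has torsion canonical class and no divisors.

By (K2), this model has a finite cover $S$ which is a simple torus or a simple irreducible symplectic variety. A simple torus contains no curves, and Lemma \ref{l:big} applies to any K\"ahler class.

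In the symplectic case $\NS(S)$ is negative semidefinite. So there is a class $\beta\ne0$ in the closed positive cone that is orthogonal to $\NS(S)$. We take $q(\beta)>0$ if $\NS(S)$ is definite, and $\beta=c_1(L)$ in the radical otherwise. The degree on a curve is $q$-dual to a class in $\NS(S)_\Q$, so $\beta$ vanishes on all curves.

Let $\omega$ be a K\"ahler class. For $t>0$, the class $\beta+t\omega$ is positive on curves and has positive top self-intersection. By (K3), it is K\"ahler as soon as it is nef. Decreasing $t$ to zero shows that $\beta$ is nef. Proposition \ref{p:isotropic} excludes the degenerate case. So $\beta$ is big, and Lemma \ref{l:big} applies on a resolution.
\end{proof}

\section{Fibrations over a projective base}

Let $f:Y\to B$ be a surjective morphism with connected fibers of dimension $g>0$, from a compact K\"ahler manifold $(Y,\omega)$ to a projective manifold. Let $B^\circ$ be a dense Zariski open set over which $f$ is smooth. On $B^\circ$ put $\UU=R^1f_*\Q$, a VHS with a real polarization defined by $\omega$. A \emph{base change} means replacing $B$ by a smooth projective cover and $Y$ by a K\"ahler resolution of the main component.

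We can approximate the real polarization by a flat rational form. The two differ by a flat automorphism of $\UU_\R$ close to the identity. Transporting the Hodge filtration by this automorphism gives a \emph{rationally} polarized VHS $\UU^\sharp$ on the same local system. In particular $\UU$ is semisimple, its local monodromies are quasi-unipotent, and its connected algebraic monodromy group is semisimple \cite{Del}.

\begin{lemma}\label{l:unitary}
If $\UU_\C$ has no unitary summand, then its flat endomorphisms preserve the Hodge decomposition, and $\UU$ is rationally polarizable.
\end{lemma}
\begin{proof}
The Hodge components of a flat endomorphism are flat. The image of one of type $(1,-1)$ or $(-1,1)$ is a flat subbundle of a single Hodge bundle, so it is unitary. This proves the first assertion, which implies $\UU=\UU^\sharp$.
\end{proof}

\begin{proposition}\label{p:unitary}
If $a(Y)=\dim B$ and $\UU_\C$ has a unitary summand, then $Y$ is covered by traps.
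\end{proposition}
\begin{proof}
Let $\VV$ be a $\Q$-isotypic component of $\UU^\sharp$ with a unitary complex summand. It is a polarized sub-VHS. Its irreducible complex summands are Galois conjugate, so unipotent monodromy elements act trivially on it. After a base change its local monodromies are therefore trivial, and it extends to a VHS on $B$. We pull it back to $Y$.

Let $H\subset H^1(Y,\VV^\vee)$ be the subspace of classes that vanish on the normalization of every curve. It is a rational Hodge substructure of weight zero. If $H\ne0$, we apply Proposition \ref{p:hodge} to the tautological class in $H^1(Y,\VV^\vee\otimes H^\vee)$.

Suppose that $H=0$. Then $H^1(Y,\VV^\vee)$ embeds in the cohomology of finitely many curves, so it is rationally polarizable. By the invariant cycle theorem with coefficients \cite{Del,Zuc}, restriction to a fiber maps it onto $U=\Hom(\VV,\UU)$, the space of flat homomorphisms. Hence $U$ is polarizable, and this surjection of Hodge structures splits.

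The image $\UU'\neq0$ of $\VV\otimes U\to\UU$ is then a polarizable VHS of weight one. It is a direct summand of $\VV\otimes U$, so it extends to $B$. The splitting yields a Hodge class in $H^1(Y,\UU'^\vee)$ that restricts on a fiber to the inclusion $\UU'\subset\UU$. A multiple of it is the class of a normal function \cite{Zuc}. This is a holomorphic map over $B$ from $Y$ to the projective abelian scheme defined by $\UU'^\vee$. It is non-constant on the fibers, so $a(Y)>\dim B$, a contradiction.
\end{proof}

Next we consider projective fibers. The last step of the following proof is close to arguments in \cite{CH}.

\begin{lemma}\label{l:sigma}
Suppose that very general fibers of $f$ are projective and that $Y$ is not. After a base change, the following hold.
\begin{enumerate}
\item All fibers of $f$ are Moishezon.
\item There is a holomorphic $2$-form $\sigma$ on $Y$ that pulls back to zero on every projective manifold mapping to $Y$, and whose mixed component $\tau\in H^0(B^\circ,\Omega^1_B\otimes F^1\UU)$ is non-zero.
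\end{enumerate}
\end{lemma}
\begin{proof}
By Baire's theorem, some multivalued flat rational class is of type $(1,1)$ on all smooth fibers and is ample on one fiber $F$. The Hodge norm is flat on classes that are everywhere of type $(1,1)$. So the monodromy orbit of this class is finite. After a base change it is the restriction of a class $\eta\in H^2(Y,\Q)$.

The sheaf $R^2f_*\OO_Y$ is torsion free \cite{Tak}, so $\eta$ has zero image in it. Thus, locally over $B$, a multiple of $\eta$ is the class of a line bundle. These line bundles are big on very general fibers: this holds near $F$, and it propagates because bigness is numerical and $B$ is connected. So $f$ is locally bimeromorphic to a projective morphism, which gives (1).

Let $P$ be the image of $H^2(Y,\Q)$ in $\prod H^2(Z,\Q)$, where $Z$ runs over all projective manifolds mapping to $Y$. This Hodge structure is polarizable. Hence $\eta|_F$ lifts to a Hodge class of $P$, and we may choose $\eta$ to map to that class. Then $\sigma=\eta^{2,0}$ vanishes on each $Z$, and in particular on the smooth fibers.

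Suppose that $\tau=0$. Then $\sigma=f^*\sigma_B$ for a holomorphic form $\sigma_B$. Put $\delta=(g+1)\int_F\eta^g$. By the projection formula, the $(2,0)$-part of $f_*\eta^{g+1}$ is $\delta\sigma_B$. So $\eta-\delta^{-1}f^*f_*\eta^{g+1}$ is a rational $(1,1)$-class that is ample on $F$. Adding a large multiple of an ample class from $B$ makes it big. Then $Y$ is projective, a contradiction.
\end{proof}

We need the Ax--Schanuel theorem of \cite[Theorem A]{BCFN} in the following form. Let $\mathcal P\to B^\circ$ be an algebraic principal $\mathbf G$-bundle with a flat connection whose Galois group is $\mathbf G$. Assume that $\mathbf G$ is connected and perfect. (Such a group is sparse in the sense of \cite{BCFN}, since a Lie algebra and its algebraic hull have the same derived algebra.) Let $\mathcal V$ be a component of the intersection of a horizontal leaf with an algebraic subvariety $V\subset\mathcal P$. If $\dim V<\dim\mathcal V+\dim \mathbf G$, then the image of $\mathcal V$ is not Zariski dense in $B^\circ$.

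\begin{lemma}\label{l:AS}
In the situation of Lemma \ref{l:sigma}, suppose that $\UU_\C$ has no unitary summand. Then the foliation $\ker\tau$ has algebraic leaves.
\end{lemma}
\begin{proof}
After a base change, the algebraic monodromy group of $\UU$ is connected. No unitary summand is created. By Lemma \ref{l:unitary}, $\UU_\C$ is a sum of irreducible local systems $\EE$ that are sub-VHS. It suffices to treat the kernel of one non-zero component of $\tau$, which we again call $\tau$. It is $\nabla$-closed, and it takes values in $F^1\EE\ne\EE$.

On a general complete intersection curve in $B$, the square of the $L^2$ norm of $\tau$ is a constant times the integral of $f_*(\sigma\wedge\bar\sigma\wedge\omega^{g-1})$, which is finite. So $\tau$ has moderate growth and is algebraic. Its restriction to the curve is a non-zero harmonic form, so $[\tau]\ne0$ in $H^1(B^\circ,\EE)$ \cite{Zuc}.

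Let $E$ be a fiber of $\EE$ and $\mathbf G_0\subset GL(E)$ the algebraic monodromy group. The equation $\nabla s=\tau$ has regular singularities. Its Galois group $\mathbf G\subset E\rtimes\mathbf G_0$ is the Zariski closure of its monodromy. This group has no fixed point in $E$, because $[\tau]\neq0$. So it is not reductive, and $\mathbf G=E\rtimes\mathbf G_0$ by irreducibility. The leaves of $\ker\tau$ are the level sets of a multivalued solution $s$.

The Zariski closures of very general leaves are the fibers $B_t$ of a rational fibration \cite{Bon}. The algebraic monodromy group $\mathbf N$ of the equation on $B_t$ is normal in $\mathbf G$. Hence $\mathbf N\cap E$ is $0$ or $E$.

If $\mathbf N\cap E=0$, then $\mathbf N$ commutes with $E$, so it is trivial. Then $s$ is rational on $B_t$. It is constant on Zariski dense leaves, so it is constant. Thus $B_t$ is a leaf, as required.

Suppose that $\mathbf N=E\rtimes\mathbf N_0$. If $\mathbf N_0$ is finite, then $F^1\EE$ is constant on a finite cover of $B_t$. The periods of $\tau$ on that cover lie in the proper subspace $F^1E$, which is impossible.

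If $\mathbf N_0$ is infinite, its identity component is semisimple and has no invariants in $E$. After a finite cover of $B_t$, the group $\mathbf N$ is therefore connected and perfect. On the principal $\mathbf N$-bundle $\mathcal P$ of the equation, the position of the zero section in an affine frame defines an algebraic map $\mathcal P\to E$. Its fibers have codimension $\dim E$. On a horizontal leaf its level sets are those of $s$, and they have codimension at most $\dim F^1E<\dim E$. By Ax--Schanuel, the leaves are not Zariski dense in $B_t$. This is a contradiction.
\end{proof}

\begin{proposition}\label{p:projfib}
If $a(Y)=\dim B$ and very general fibers of $f$ are projective, then $Y$ is covered by traps.
\end{proposition}
\begin{proof}
Take $\sigma$ as in Lemma \ref{l:sigma}. By Proposition \ref{p:unitary} we may assume that $\UU_\C$ has no unitary summand. By Lemma \ref{l:AS} and flattening, there is a smooth projective modification $B'\to B$ with two properties. The foliation $\ker\tau$ is induced by a fibration $h:B'\to S$ onto a projective manifold of positive dimension. The main component $\bar Y\subset Y\times B'$ of the fiber product is flat over $B'$.

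Let $\beta$ be the push-forward of $\sigma\wedge\bar\sigma\wedge\omega^{g-1}$ from $\bar Y$ to $B'$. It is a closed positive $(1,1)$-current. On a dense open set it is a positive multiple of the Hermitian form $\|\tau\|^2$. For a curve $\Gamma\subset B'$ with preimage $\bar Y_\Gamma$,
\[ \beta\cdot\Gamma=\int_{\bar Y_\Gamma}\sigma\wedge\bar\sigma\wedge\omega^{g-1}\ge0 .\]

We claim that this number is zero if $\Gamma$ is the image of a curve in $\bar Y$. Every component of $\bar Y_\Gamma$ dominates $\Gamma$ and has Moishezon fibers. If a component contains a curve dominating $\Gamma$, it is Moishezon by (K4). Any component that meets it in a set dominating $\Gamma$ then contains such a curve too. The fibers are connected, so all components are Moishezon. Thus $\sigma$ vanishes on them, and the claim follows.

As a function on curves, $\beta$ defines a nef class in $N^1(B')_\R$. It vanishes on general complete intersection curves in a general fiber of $h$. So it is numerically trivial on that fiber. After passing to higher models of $B'$ and $S$, we have $\beta\equiv h^*\beta_S$ for an $\R$-divisor $\beta_S$ (\cite{Leh}, \cite[Lemma 3.1]{LP}).

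Let $\theta$ be a Hodge form on $B'$ and $k=\dim B'-\dim S$. The positive current $h_*(\beta\wedge\theta^k)$ is strictly positive on an open set, so its class is big \cite{Bou}. On curves this class agrees with a positive multiple of $\beta_S$. Hence $\beta_S$ is big \cite{BDPP}. By the claim, Lemma \ref{l:big} applies to a resolution of $\bar Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:traps}]
Let $X$ be non-projective. We use Lemma \ref{l:funct} throughout.

The base of the maximal rationally connected fibration of $X$ is not projective. Indeed, its fibers are projective and have no $1$-forms, so a projective base would contradict Lemma \ref{l:sigma}(2). We may thus assume that $X$ is not uniruled, so that $K_X$ is $\Q$-effective by (K1). By Proposition \ref{p:a0} we may assume that $a(X)>0$.

Make the algebraic reduction holomorphic, and let $H$ be the pull-back of a general very ample divisor. Let $X'$ be a good minimal model of $(X,\frac12H)$, and $f:X'\to B$ its Iitaka fibration. Then $\dim B=a(X)<\dim X$. Both $K_{X'}$ and the image of $H$ are $\Q$-effective. So a general fiber $F$ is klt with $K_F\sim_\Q0$. Take $F$ to be very general.

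If $a(F)>0$, apply Proposition \ref{p:projfib} to the relative algebraic reduction (K4). So assume that $a(F)=0$. By (K2), $F$ has a quasi-\'etale cover $T\times\prod S_j$, where $T$ is a torus and the $S_j$ are irreducible symplectic.

\emph{Case 1: $\dim T>0$.} Choose a Zariski open set $B^\circ$ that is an Artin neighborhood, and over which the smooth locus $X^\circ$ of $f$ is a topological fiber bundle. The sequence
\[1\to\pi_1(F_{\rm reg})\to\pi_1(X^\circ)\to\pi_1(B^\circ)\to1\]
is exact. It remains exact after profinite completion, since $\pi_1(B^\circ)$ is good in the sense of Serre. So there is a finite \'etale cover of $X^\circ$ whose fibers dominate the given cover of $F_{\rm reg}$. By Grauert--Remmert it extends to a cover of $X'$.

After resolution and Stein factorization, very general fibers of this cover have $b_1>0$ and $a=0$. Their Albanese tori are therefore not projective. By Lemma \ref{l:unitary} there is a unitary summand, and Proposition \ref{p:unitary} applies.

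\emph{Case 2: $T$ is a point.} Let $Y$ be a K\"ahler resolution of $X'$. Map a resolution of a general slice $S_j$ to $Y$. The image of $H^2(Y,\Q)$ is a Hodge structure whose real span contains a big class. Since $a(S_j)=0$, it has a non-zero $(2,0)$-part. So a general holomorphic $2$-form $\sigma$ on $Y$ pulls back to a symplectic form on $\prod S_j$.

Nearby fibers have torsion canonical class, so $\sigma$ is non-degenerate on their smooth loci as well. The $\sigma$-orthogonal complement of the fibers lifts local vector fields of $B$ outside a set of codimension two. The lifts extend by normality. Their flows trivialize $f$ near $F$.

The variety $F$ has no vector fields. So the space of isomorphisms from $F$ to the fibers of $f$ has discrete fibers over $B$. It is Zariski open in a relative Douady space, whose components are compact \cite{Fjk}. The component containing our local trivialization gives a cover $\tilde B\to B$ such that $X'\times_B\tilde B$ has main component bimeromorphic to $F\times\tilde B$. So a cover of $X$ dominates $F$, and we conclude by Proposition \ref{p:a0}.
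\end{proof}

\part{Termination of flips}

In Sections \ref{s:special} and \ref{s:final}, the phrase ``termination below dimension $n$'' refers to flips of compact K\"ahler generalized klt pairs of dimension less than $n$.

\section{Flips near a trap}\label{s:special}

We first check that special termination (\cite{Fuj07}, \cite{HLi}) holds in our setting.

\begin{proposition}\label{p:special}
Assume termination below dimension $n$. In any MMP $(Y_j,\Delta_j+\M)$ of $\Q$-factorial compact K\"ahler generalized dlt pairs of dimension $n$, all but finitely many steps are isomorphisms near $\lfloor\Delta_j\rfloor$.
\end{proposition}
\begin{proof}
By Lemma \ref{l:cycles} we may assume that all steps are flips. By \eqref{e:mono} we may assume that no $F_j$ contains an lc center. We show by induction on $d$ that the flips eventually avoid all lc centers of dimension $d$. This is clear for $d=0$.

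Let $S_j$ be the successive transforms of a center of dimension $d$. They are normal. Adjunction gives generalized dlt pairs $(S_j,\Theta_j+\M|_S)$ with a common nef part. The coefficients of $\Theta_j$ lie in a fixed DCC set \cite[Proposition 4.9]{BZ}. By induction the flips eventually avoid $\lfloor\Theta_j\rfloor$.

Restrict the difference of crepant boundaries to the strict transform of $S_j$. This shows that log discrepancies over $S_j$ do not decrease. They increase exactly for divisors centered in $S_j\cap F_j$.

Suppose that a prime divisor $E\subset S_{j+1}$ lies in $F_j^+$. On all earlier models it has log discrepancy less than $1$, and its center is outside the non-klt locus. There are finitely many such divisors. Each can occur only finitely often, because its coefficients form a strictly decreasing sequence in the DCC set. So eventually $F_j^+$ contains no divisor of $S_{j+1}$. By Lemma \ref{l:cycles}, eventually $F_j$ contains no divisor of $S_j$ either.

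From then on, every step that meets $S_j$ induces a flip of $(S_j,\Theta_j+\M|_S)$. The non-klt locus is the support of a $\Q$-Cartier divisor, cut out by the components of $\lfloor\Delta_j\rfloor$ that do not contain $S_j$. Subtracting a small multiple of this divisor gives flips of generalized klt pairs. As $d<n$, there are only finitely many.
\end{proof}

\begin{proposition}\label{p:avoid}
Assume termination below dimension $n$. Let $(X_i,B_i+\M)$ be a sequence of flips of generalized klt pairs of dimension $n$, and let $G$ be a trap on $X_0$. Then for $i\gg0$ the set $F_i$ is disjoint from the image of $\Supp G$ in $X_i$, taken through a common resolution.
\end{proposition}
\begin{proof}
For $t\ge0$, let $\mathcal P_i^t$ be the generalized pair on $X_i$ obtained by adding $tG$ to the boundary and $-tG$ to the nef part. This is allowed because $-G$ has non-negative degree on curves. The adjoint class does not depend on $t$, and the log discrepancies are $A_i(E)-t\,\mathrm{ord}_E(G)$.

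\smallskip
\emph{Claim. If $t>0$ and $F_i$ avoids the non-lc locus $N_i$ of $\mathcal P^t_i$ for all $i\gg0$, then $F_i$ avoids the non-klt locus for all $i\gg0$.}
\smallskip

We may assume that the hypothesis holds for all $i\ge0$. On a log resolution of $\mathcal P_0^t$, let $\Gamma$ be the crepant boundary. Let $\Delta$ be the strict transform of the boundary, truncated at $1$, plus the reduced exceptional divisor. Run the MMP for $\Delta$ over $X_0$. Its adjoint class is relatively equivalent to $\Delta-\Gamma$, which is supported in $\lfloor\Delta\rfloor$. So every step meets $\lfloor\Delta\rfloor$, and the MMP terminates by Proposition \ref{p:special}.

We obtain a $\Q$-factorial dlt model $Y_0\to X_0$ whose adjoint class is nef over $X_0$. By the negativity lemma $\Delta\le\Gamma$ on $Y_0$, with equality away from $N_0$.

Now run the MMP with scaling on $Y_0$ over $Z_0$. The adjoint class is nef over $Z_0\setminus P_0$, so all steps lie over $P_0$. Near the preimage of $P_0$, it is also the adjoint class of the crepant pull-back of $\mathcal P_0^{t-\epsilon}$. For small $\epsilon>0$ that pull-back has effective boundary and is klt there. By (M1) the MMP terminates, with a model $Y_1$.

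Near $P_0$ the ample model is $X_1$. Hence there is a morphism $Y_1\to X_1$ with the same properties as $Y_0\to X_0$. Continuing in this way gives a single MMP of dlt pairs, which eventually avoids $\lfloor\Delta\rfloor$ by Proposition \ref{p:special}. If $F_i$ meets the non-klt locus, then by \eqref{e:mono} the $i$-th flip changes the log discrepancy of some divisor centered in $\lfloor\Delta\rfloor$. This proves the claim.

Let $t_i$ be the largest $t$ for which $\mathcal P_i^t$ is lc near $F_i$. It is finite exactly when $F_i$ meets the image of $\Supp G$. Suppose that this happens infinitely often. By (M2), $t=\liminf t_i$ is finite and $t_i\ge t$ for $i\gg0$. By the claim (or trivially if $t=0$), there is $i_0$ with $t_i>t$ for all $i\ge i_0$.

Choose $\epsilon>0$ such that $\mathcal P^t_{i_0}$ and $\mathcal P^{t+\epsilon}_{i_0}$ have the same non-klt locus. All later flips are isomorphisms near this locus. By \eqref{e:mono}, its image is the non-klt locus of $\mathcal P_i^{t+\epsilon}$ for every $i\ge i_0$. So $t_i>t+\epsilon$, which contradicts the definition of $t$.
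\end{proof}

\section{Proof of the main theorem}\label{s:final}

\begin{proposition}\label{p:onediv}
Let $(X_i,B_i+\M)$ be a sequence of flips of compact K\"ahler generalized klt pairs. Suppose that for each divisor $E$ over $X_0$ the sequence $A_i(E)$ changes only finitely often. Then the sequence of flips is finite.
\end{proposition}
\begin{proof}
Take a log resolution of a generalized klt pair, with reduced snc divisor $\Sigma=\sum E_j$ containing the boundary. Then
\[ A(E)=A_{(W,\Sigma)}(E)+\sum_j\mathrm{ord}_E(E_j)\,A(E_j). \]
The first term is a non-negative integer, and it vanishes only for toroidal $E$. This has two consequences.
\begin{enumerate}
\item[(a)] Below any bound, $A$ takes finitely many values.
\item[(b)] Let $b$ be the least log discrepancy of a divisor centered in a given proper closed analytic set. Then only finitely many divisors centered in that set have $A(E)<b+1$. To see this, arrange that the preimage of the set is a union of components of $\Sigma$. All such $E$ are then toroidal.
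\end{enumerate}

Suppose that the sequence is infinite. Let $b_i$ be the least value of $A_i$ on divisors centered in $F_i$. By Lemma \ref{l:lsc}, $b=\liminf b_i$ is finite. We may assume that $b_i>b-\frac12$ for all $i$.

Let $\mathcal S$ be the set of divisors with $A_0(E)\le b$ whose log discrepancy changes at some step. By (a), $A_0$ takes no value in $(b,b+\epsilon]$ for some $\epsilon>0$. For infinitely many $i$ we have $b_i\le b+\epsilon$, and a divisor computing $b_i$ then lies in $\mathcal S$. Each divisor changes finitely often, so $\mathcal S$ is infinite.

If $E\in\mathcal S$ first changes at step $i$, then $b_i\le A_0(E)<b_i+1$. By (b), each step is the first change for only finitely many $E\in\mathcal S$. By (a), the values of $A_0$ below $b$ are at most $b-\epsilon'$ for some $\epsilon'>0$. Only finitely many steps have $b_i\le b-\epsilon'$. Hence only finitely many $E\in\mathcal S$ have $A_0(E)<b$, and these eventually stop changing. It follows that $b_i\ge b$ for $i\gg0$, and that $b_i=b$ infinitely often.

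Choose $d$ such that, for infinitely many $i$, the set $F_i$ contains a $d$-dimensional center of log discrepancy $b$. Put
\[ W_i=\{x\in X_i:\mld(x)\le b+d\}. \]
By Lemma \ref{l:lsc} this is a closed analytic set, and it contains these centers. The flip identifies $W_i\setminus F_i$ with $W_{i+1}\setminus F_i^+$.

For $i\gg0$, every divisor centered in $F_i^+$ has $A_{i+1}>b$. So a general point of a subvariety $Q\subset F_i^+$ has $\mld>b+\dim Q$. Therefore $\dim(W_{i+1}\cap F_i^+)<d$. By Lemma \ref{l:cycles}, the non-negative integers $c_d(W_i)$ are eventually non-increasing and drop infinitely often. This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We prove both statements by induction on $n$. Assume $\mathrm T_{n-1}$. By (2) in lower dimensions, termination holds below dimension $n$.

In the $\Q$-factorial dlt case, the flips eventually avoid $\lfloor B\rfloor$ by Proposition \ref{p:special}. Lowering its coefficients reduces us to the klt case. Then $X$ and all the $X_i$ and $Z_i$ have rational singularities. If $X$ is Moishezon, they are all projective \cite{Nam}, and $\mathrm T_n$ applies. It remains to prove termination when $X$ is not Moishezon.

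Let $E$ be a divisor over $X$, realized on a compact K\"ahler manifold $Y$. By Theorem \ref{t:traps} there is a trap $G$ on $Y$ through a point of $E$. On every higher model, $\Supp G$ meets the strict transform of $E$. So whenever $c_{X_i}(E)\subset F_i$, the set $F_i$ meets the image of $\Supp G$. By Proposition \ref{p:avoid} this happens for only finitely many $i$. Hence $A_i(E)$ changes finitely often, and Proposition \ref{p:onediv} completes the proof.
\end{proof}

\begin{remark}
If all coefficients are rational, so are the finite thresholds $t_i$ in Proposition \ref{p:avoid}. The claim there is needed only when $t$ equals some $t_i$. So the whole induction stays among pairs with rational coefficients, as asserted in the introduction.
\end{remark}

\appendix
\section{A note on the choice of model in Lemma \ref{l:sigma}}

In Lemma \ref{l:sigma} the base change is chosen so that $f$ is smooth outside a simple normal crossing divisor of $B$. This can always be arranged by a further modification. On such a model the sheaves $R^if_*\omega_Y$ are locally free, by the K\"ahler version of Koll\'ar's theorem (Nakayama, Saito, Takegoshi \cite{Tak}). By relative duality, so are the sheaves $R^if_*\OO_Y$. This is the torsion-freeness used in the proof.

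\end{document}
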